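\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\Bes}[1]{\dot B^{-1}_{\infty,#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Double exponential bounds]{Double exponential bounds for solutions of\\
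3-D Navier--Stokes equations in the endpoint\\
critical Besov spaces $\dot B^{-1}_{\infty,q}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ be a classical solution of the three-dimensional Navier--Stokes equations on
$[0,T]$ whose norm in $\Bes{\infty}$, the largest critical space, stays below $M\ge2$.
We prove that, for $1\le q<\infty$ and an absolute constant $C$,
\[
\sqrt T\,\|u(T)\|_{L^\infty}\lesssim
\exp\Bigl(\max\bigl\{1,\|u(T)\|_{\Bes{q}}^q\bigr\}\exp\bigl(qM^{C}\bigr)\Bigr),
\]
together with the corresponding bounds for all spatial derivatives. This removes one
exponential from a theorem of Hu, Nguyen, Nguyen and Zhang, and extends it to all the
critical spaces $\dot B^{-1+3/p}_{p,q}$ with $p\le\infty$ and $q<\infty$. Each of these
norms exceeds a power of $\ln|\ln(T_*-t)|$ along a sequence of times approaching a blowup
time $T_*$. The proof combines a Carleman estimate of Hopf type with a counting argument,
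which shows that vorticity can resist backward uniqueness only on a set of dimension
greater than one.

\medskip
\noindent\textit{Keywords: quantitative regularity, blowup rates, critical Besov spaces,
Carleman inequalities.}

\medskip
\noindent\textit{Mathematics Subject Classification: 35Q30, 35B44, 76D05.}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview of the literature}
We study the incompressible Navier--Stokes system with unit viscosity,
\begin{equation}\label{NS}
\partial_tu-\Delta u+u\cdot\nabla u=-\nabla P,\qquad \nabla\cdot u=0,
\end{equation}
for a velocity $u$ and a pressure $P$ on $[0,T]\times\R^3$. Following \cite{Tao}, we call a
solution \emph{classical} if it is smooth and every derivative of $u$ and $P$ lies in
$L^\infty_T(L^2)$. A solution \emph{blows up} at $T_*<\infty$ if it is classical on $[0,T]$
for each $T<T_*$ and has no classical extension to $[0,T_*]$.

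The map $u(t,x)\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves \eqref{NS}. The spaces
\begin{equation}\label{chain}
L^3\hookrightarrow L^{3,q}\hookrightarrow \dot B^{-1+\frac3p}_{p,q}
\hookrightarrow \Bes{q}\hookrightarrow\Bes{\infty},
\qquad 3<p<\infty,\quad 3\le q<\infty,
\end{equation}
are critical for this scaling, and the last one contains every translation invariant
critical space.

Escauriaza, Seregin and \v Sver\'ak \cite{ESS} proved that the $L^3$ norm cannot stay
bounded up to a blowup time. Their theorem was extended to $L^{3,q}$ by Phuc \cite{Phuc},
and to $\dot B^{-1+3/p}_{p,q}$ with $3<p,q<\infty$ by Gallagher, Koch and Planchon
\cite{GKP} and Albritton \cite{Alb}. Albritton and Barker \cite{AB} used the smallness of
the final value in $\Bes{\infty}$ as a regularity criterion, for solutions with data in
$\dot B^{-1+3/p}_{p,\infty}$. All these proofs need $p<\infty$. For $p=\infty$, Cheskidov
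and Shvydkoy \cite{CS} obtained regularity when $u$ is continuous in time with values in
$B^{-1}_{\infty,\infty}$, or has small jumps. Seregin and Zhou \cite{SZ} showed that a
bound in $\Bes{\infty}$ controls the scale invariant local energies.

The quantitative theory begins with Tao \cite{Tao}, who bounded
$\sqrt T\|u(T)\|_{L^\infty}$ by a triple exponential of a power of
$\|u\|_{L^\infty_T(L^3)}$. Barker and Prange \cite{BP} obtained localized estimates under a
bound in $L^{3,\infty}$, and Palasek \cite{Pal} obtained double exponential bounds for
axisymmetric solutions and in certain weighted spaces. In Besov spaces, Hu, Nguyen, Nguyen
and Zhang \cite[Theorem 1.1]{HNNZ} proved the following. If $3<p<\infty$, $M,A\ge2$ and
\begin{equation}\label{HNNZhyp}
\|u\|_{L^\infty_T(\dot B^{-1+3/p}_{p,\infty})}\le M,\qquad
\sup_{0<t<T}\bigl\||D|^{-1+\frac3p}u(t)\bigr\|_{L^p}^p\le A,
\end{equation}
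then
\begin{equation}\label{HNNZbound}
t^{\frac{1+|\alpha|}2}\|\nabla^\alpha u(t)\|_{L^\infty}\lesssim_{|\alpha|}
\exp\bigl(2^{|\alpha|}A\exp(\exp(M^{c_p}))\bigr).
\end{equation}
Very recently Liu and Meng \cite{LM} removed one exponential from Tao's theorem. They showed
that $\|u\|_{L^\infty_T(L^3)}\le A$, with $A\ge2$, implies
$\sqrt T\|u(T)\|_{L^\infty}\le\exp(\exp(CA^{805}))$.

The purpose of this paper is to prove a double exponential bound in $\Bes{q}$, and hence in
every space of \eqref{chain} except the last.

\subsection{Main results and strategy of the proofs}

\begin{theorem}[Quantitative regularity]\label{thm1}
There is an absolute constant $C_*\ge1$ with the following property. Let $(u,P)$ be a
classical solution of \eqref{NS} on $[0,T]\times\R^3$ such that
\begin{equation}\label{hypM}
\|u\|_{L^\infty_T(\Bes{\infty})}\le M
\end{equation}
for some $M\ge2$. Let $t\in(0,T]$, $1\le q<\infty$ and $A\ge1$ satisfy
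\begin{equation}\label{hypA}
\|u(t)\|_{\Bes{q}}^q\le A .
\end{equation}
Then, for every multi-index $\alpha$,
\begin{equation}\label{mainbound}
t^{\frac{1+|\alpha|}2}\|\nabla^\alpha u(t)\|_{L^\infty}\lesssim_{|\alpha|}
\exp\Bigl((1+|\alpha|)\,A\exp\bigl(qM^{C_*}\bigr)\Bigr).
\end{equation}
\end{theorem}

This estimate yields the following blowup rates.

\begin{theorem}[Blowup rates]\label{thm2}
Let $u$ blow up at $T_*<\infty$, let $1\le q<\infty$, and put
$M(t):=\max\{2,\sup_{0\le s\le t}\|u(s)\|_{\Bes{\infty}}\}$. For all $t$ sufficiently close
to $T_*$,
\begin{equation}\label{rate1}
\exp\bigl(M(t)^{C_*}\bigr)\bigl(1+\|u(t)\|_{\Bes{q}}\bigr)\ge\tfrac14|\ln(T_*-t)|^{\frac1q}.
\end{equation}
Moreover,
\begin{equation}\label{rate2}
\limsup_{t\nearrow T_*}
\frac{\exp\bigl(\|u(t)\|_{\Bes{\infty}}^{C_*}\bigr)\,\|u(t)\|_{\Bes{q}}}
{|\ln(T_*-t)|^{1/q}}>0,
\end{equation}
and, with the absolute exponent $b=1/(2C_*)$,
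\begin{equation}\label{rate3}
\limsup_{t\nearrow T_*}\frac{\|u(t)\|_{\Bes{q}}}{\bigl(\ln|\ln(T_*-t)|\bigr)^{b}}=+\infty .
\end{equation}
\end{theorem}

\begin{remark}
Bernstein's inequality and the bound $\sum_j\|\dot\Delta_jg\|_{L^p}^p\lesssim_p\|g\|_{L^p}^p$,
valid for $p\ge2$, give
\[
\|f\|_{\Bes{q}}\lesssim\|f\|_{\dot B^{-1+3/p}_{p,q}},\qquad
\|f\|_{\Bes{p}}\lesssim_p\bigl\||D|^{-1+\frac3p}f\bigr\|_{L^p}.
\]
So under \eqref{HNNZhyp}, Theorem \ref{thm1} with $q=p$ replaces the right-hand side of
\eqref{HNNZbound} by $\exp((1+|\alpha|)A\exp(M^{c_p}))$. Both norms in the hypothesis are
weakened, and the second is needed at one time only. By \eqref{chain}, we also obtain a
double exponential bound from the single assumption $u\in L^\infty_T(X)$, where $X$ is $L^3$,
$L^{3,q}$ or $\dot B^{-1+3/p}_{p,q}$ with $p\le\infty$ and $q<\infty$. The case $X=L^3$ is
due to Liu and Meng, whose exponent $805$ is far smaller than our $C_*$.
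\end{remark}

\begin{remark}
Suppose that some solution blows up at $T_*$ and obeys
$|u(t,x)|\lesssim(|x|+\sqrt{T_*-t})^{-1}$. Its bounds in $L^2$, $L^{3,\infty}$ and $L^\infty$
give
\[
2^{-j}\|\dot\Delta_ju(t)\|_{L^\infty}\lesssim\min\bigl\{2^{j/2},\,1,\,2^{-j}(T_*-t)^{-1/2}\bigr\}.
\]
Then \eqref{hypM} holds up to $T_*$, and \eqref{hypA} holds with $A\lesssim|\ln(T_*-t)|$ near
$T_*$. Such a solution would show that $q=\infty$ is not allowed in \eqref{rate3}, and that
the exponential dependence on $A$ in \eqref{mainbound} is optimal. (An announcement by
Alp\"oge and Buckmaster of a discretely self-similar Type I singularity is reported in
\cite{LR}. We make no use of it.) The best bound one could then hope for is a single
exponential, with a power of $M$ in place of $\exp(qM^{C_*})$. We have not been able to prove
or disprove such a bound.
\end{remark}

\noindent\textbf{New ingredients and outline of the proof.}
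As in \cite{Tao}, a count of scales reduces Theorem \ref{thm1} to a statement at one scale.
This is Lemma \ref{key}: if the final velocity is smaller than $\exp(-M^C)$ on $M^C$
consecutive dyadic frequencies, then $u$ is regular at the scale in the middle of this range.

To apply backward uniqueness to the vorticity $\omega$, one needs a large region where $u$ is
already known to be regular. An annulus is used in \cite{Tao,HNNZ} and a slab in \cite{LM}.
These regions exist because, when $p<\infty$, the solution concentrates at boundedly many
places at each scale. Assumption \eqref{hypM} gives us much less. We only know that the
concentration set is at most one-dimensional, in the sense that it meets at most $M^C/r$ cubes
of side $r$ in a unit ball. A set of this size can cross every annulus and every slab.

We therefore do not prescribe the shape of the regular region. Instead we follow the set
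$\Sigma(t)$ of points at which $|\omega|$ reaches the value $1$ at some time after $t$. This
set shrinks as $t$ increases, and we use three facts about it.

The first is an estimate of Hopf type (Proposition \ref{hopf}). If a ball of radius $R$ avoids
$\Sigma(t)$ and $|\omega|\le e^{-\lambda}$ near its center, then shortly afterwards
$|\omega|\le e^{-\kappa\lambda d/R}$ at distance $d$ from its boundary. It is essential that
the exponent is linear in $d$ and that $\kappa$ does not depend on $M$.

The second is that smallness of $\omega$ next to $\Sigma(t)$ erodes this set, at a speed
almost proportional to $\lambda$ (Proposition \ref{clearing}). Thus a point can stay in
$\Sigma(t)$ only if other points of $\Sigma(t)$ shield it.

The third is a count of these shields. If the erosion is stopped at one place for a long time,
then the shield is very strong there. Otherwise the smallness can be led around the place
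where it is stopped, and it must be stopped at many other places simultaneously. In both
cases a suitably weighted one-dimensional content doubles when the scale is divided by an
absolute constant. After $O(\ln M)$ such steps this contradicts the bound $M^C/r$. Since only
$O(\ln M)$ steps are needed, all lengths, times and Carleman parameters are powers of $M$.
This is why the bound is a double exponential.

\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{sec:pre} fixes the notation and recalls the local regularity theory. Section
\ref{sec:est} contains weighted energy estimates and a Carleman inequality, whose proof is in
Appendix \ref{app}. Section \ref{sec:prop} deals with the propagation of smallness. The key
lemma and the two theorems are proved in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
\ 

$\bullet$ The letters $C,c$ denote positive absolute constants, and $X\lesssim Y$ means
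$X\le CY$. Any further dependence is shown by a subscript.

$\bullet$ $B(x,r)$ is the open ball, and $Z_r(t,x):=[t-r^2,t]\times B(x,r)$.

$\bullet$ The vorticity $\omega:=\nabla\times u$ solves
\begin{equation}\label{vort}
\partial_t\omega-\Delta\omega=-u\cdot\nabla\omega+\omega\cdot\nabla u .
\end{equation}
The pressure of a classical solution is $P=\sum_{i,j}\mathcal R_i\mathcal R_j(u^iu^j)$, where
the $\mathcal R_i$ are the Riesz transforms.

$\bullet$ We fix a radial function $0\le\zeta\in C_c^\infty(B(0,1))$ with integral $1$, and
set $\zeta_r:=r^{-3}\zeta(\cdot/r)$.

\subsection{Function spaces}
Let $\dot\Delta_j$, $j\in\Z$, be the homogeneous Littlewood--Paley blocks of
\cite[Chapter 2]{BCD}. The Besov norms are
\[
\|f\|_{\dot B^s_{p,q}}:=\bigl\|\bigl(2^{js}\|\dot\Delta_jf\|_{L^p}\bigr)_{j\in\Z}\bigr\|_{\ell^q}.
\]
We only apply them to functions with all derivatives in $L^2$. Write $\dot\Delta_jf=\Delta^2g$
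with $\|g\|_{L^\infty}\lesssim2^{-4j}\|\dot\Delta_jf\|_{L^\infty}$. Moving $\Delta^2$ onto
$\zeta_r$ gives
\begin{equation}\label{moll}
\|\zeta_r*\dot\Delta_jf\|_{L^\infty}\lesssim\min\{1,(2^jr)^{-4}\}\,\|\dot\Delta_jf\|_{L^\infty}.
\end{equation}
Assumption \eqref{hypM} will be used mainly through the next lemma.

\begin{lemma}\label{BS}
If $\nabla\cdot f=0$ and $\|f\|_{\Bes{\infty}}\le M$, then for all $x\in\R^3$ and $r>0$,
\[
|f(x)|\lesssim\frac Mr+\int_{B(x,r)}\frac{|\nabla\times f(y)|}{|x-y|^2}\,dy
\lesssim\frac Mr+r\sup_{B(x,r)}|\nabla\times f| .
\]
\end{lemma}

\begin{proof}
Summing \eqref{moll} over $j$ gives $\|\zeta_r*f\|_{L^\infty}\lesssim M/r$. Let
$\Gamma(x)=1/(4\pi|x|)$ and $\Gamma_r=\Gamma-\Gamma*\zeta_r$. Since $\zeta$ is radial,
$\Gamma_r$ vanishes outside $B(0,r)$ and $|\nabla\Gamma_r(x)|\lesssim|x|^{-2}$. We have
$f-\zeta_r*f=\Gamma_r*(-\Delta f)=\Gamma_r*\nabla\times(\nabla\times f)$, and it remains to
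move one curl onto $\Gamma_r$.
\end{proof}

\subsection{Local regularity}
We use two classical results.

\begin{lemma}\label{local}
Let $(u,P)$ be a smooth solution of \eqref{NS} on $Z_r(t,x)$.

{\rm(i)} There is an absolute $\eps_0>0$ such that, if
$\iint_{Z_r(t,x)}(|u|^3+|P-\bar P|^{3/2})\le\eps_0r^2$ for some function $\bar P$ of time,
then $|u|\lesssim1/r$ on $Z_{r/2}(t,x)$.

{\rm(ii)} If $|u|\le1/r$ on $Z_r(t,x)$, then $|\nabla^ku(t,x)|\lesssim_kr^{-1-k}$ for all
$k\ge0$.
\end{lemma}

Part (i) is the criterion of Caffarelli, Kohn and Nirenberg \cite{CKN}, in the form given in
\cite{Lin,ESS}. Part (ii) is Serrin's interior estimate \cite{Serrin}. It follows by
alternating interior estimates for \eqref{vort} and for the div-curl system, so it needs no
bound on the pressure. The estimate of $\nabla u$ in terms of $u$ alone, which starts this
iteration, can be found in \cite[Appendix]{CSTY}.

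\section{Some preliminary estimates}\label{sec:est}

For $z\in\R^3$ and $R>0$ let $w_{z,R}(x):=(1+|x-z|^2/R^2)^{-2}$, and define
\[
\cE_{z,R}(t):=\int_{\R^3}|u(t)|^2w_{z,R}\,dx,\qquad
\cH_{z,R}(t):=\int_{\R^3}|u(t)|^4w_{z,R}\,dx .
\]
We first observe that $\cH$ controls the pressure.

\begin{lemma}\label{epsreg}
Let $u$ be a classical solution. For all $z$ and $R$ there is a function $\bar P_{z,R}(t)$ with
\begin{equation}\label{press}
\int_{B(z,R)}|P(t)-\bar P_{z,R}(t)|^2dx\lesssim\cH_{z,R}(t).
\end{equation}
Moreover, there is an absolute $\eps_*>0$ such that
$\int_{t-r^2}^t\cH_{x,r}\le\eps_*r$ implies $|u|\lesssim1/r$ on $Z_{r/2}(t,x)$.
\end{lemma}

\begin{proof}
By scaling we take $z=0$ and $R=1$. Write $P=P_1+P_2$, where $P_1$ is generated by the
restriction of $u\otimes u$ to $B(0,2)$. Then $\|P_1\|_{L^2}^2\lesssim\cH_{0,1}$. For $|x|<1$,
the Cauchy--Schwarz inequality gives
\[
|P_2(x)-P_2(0)|\lesssim\int_{|y|\ge2}|u|^2|y|^{-4}dy\lesssim\cH_{0,1}^{1/2}.
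\]
This proves \eqref{press}. The second assertion follows from H\"older's inequality and Lemma
\ref{local}(i).
\end{proof}

Part (i) of the next lemma is a form of the theorem of Seregin and Zhou \cite{SZ} in which the
energy of the solution does not appear. The proof combines a weighted energy estimate, in the
spirit of \cite{FL}, with Hedberg's pointwise argument \cite{Hed}.

\begin{lemma}\label{energy}
Let $u$ be a classical solution on a time interval $I$, and assume that
$\|u(t)\|_{\Bes{\infty}}\le M$ on $I$, with $M\ge2$.

{\rm(i)} If $[t-2R^2,t]\subset I$, then $\cE_{z,R}(t)\lesssim M^4R$ and
$\int_{t-R^2}^t\cH_{z,R}\lesssim M^8R$.

{\rm(ii)} If $[t,t']\subset I$ and $t'-t\le R^2/M^2$, then
$\int_t^{t'}\cH_{z,R}\lesssim M^2\cE_{z,R}(t)$.
\end{lemma}

\begin{proof}
By scaling we take $z=0$ and $R=1$, and we drop these indices. Put $\cD=\int|\nabla u|^2w$.
Let $g(x)$ be the supremum over $0<r\le1$ of the averages of $|\nabla u|$ on $B(x,r)$. Since $w$
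is comparable to a constant on balls of radius $2$, the maximal theorem gives
$\int g^2w\lesssim\cD$. By Lemma \ref{BS},
\begin{equation}\label{hed}
|u|\lesssim rg+M/r,\qquad 0<r\le1 .
\end{equation}
Choose $r=(M/g)^{1/2}$ where $g\ge M$ and $r=1$ elsewhere. This gives
$|u|^2\lesssim M(g+|u|)$. If instead we square \eqref{hed} and integrate it against $w$, we get
$\cE\lesssim r^2\cD+M^2r^{-2}$ for $0<r\le1$. Hence
\begin{equation}\label{HE}
\cH\lesssim M^2(\cD+\cE),\qquad \cE^2\lesssim M^2(\cD+M^2).
\end{equation}

The energy identity reads
\[
\cE'+2\cD=\int|u|^2\Delta w+\int(|u|^2+2P)\,u\cdot\nabla w .
\]
Take a partition of unity $\chi_k=\chi(\cdot-k)$, $k\in\Z^3$, with
$\chi\in C_c^\infty(B(0,1))$. We use $\nabla\cdot u=0$, the bound \eqref{press}, and the
inequality $\sum_kw(k)w(x-k)\lesssim w(x)$, to obtain
\[
\Bigl|\int Pu\cdot\nabla w\Bigr|
=\Bigl|\sum_k\int(P-\bar P_{k,1})\,u\cdot\nabla(w\chi_k)\Bigr|
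\lesssim\Bigl(\sum_kw(k)\cH_{k,1}\Bigr)^{\frac12}\cE^{\frac12}\lesssim(\cH\cE)^{\frac12}.
\]
As $|\nabla w|+|\Delta w|\lesssim w$, it follows that
$\cE'+2\cD\lesssim\cE+(\cH\cE)^{1/2}$. By \eqref{HE} and Young's inequality,
\begin{equation}\label{gron}
\cE'+\cD\le CM^2\cE .
\end{equation}
Part (ii) follows from \eqref{gron}, Gronwall's lemma and \eqref{HE}.

The second bound in \eqref{HE} turns \eqref{gron} into $\cE'+cM^{-2}\cE^2\le CM^6$. For $C_1$
large, the function $s\mapsto C_1(M^4+M^2/(s-t+2))$ is a supersolution of this inequality which
is infinite at $s=t-2$. Thus $\cE\lesssim M^4$ on $[t-1,t]$. Then \eqref{gron} gives
$\int_{t-1}^t\cD\lesssim M^6$, and \eqref{HE} gives $\int_{t-1}^t\cH\lesssim M^8$.
\end{proof}

We now state the Carleman inequality. Let $\lambda\ge100$ and $\sigma:=\lambda^{3/4}$. On
$[t_1,t_2]\times B(0,1)$ we consider two kinds of weights.
\begin{itemize}
\item[(W1)] $\varphi=100\lambda^3(t-t_1)^2-\lambda|x|^2$, where $t_2-t_1=1/(20\lambda)$.
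\item[(W2)] $\varphi=\psi(t)(|x|^{-2}-1)$, where $\sigma\le\psi\le\lambda$,
$|\psi'|\le\lambda^2$, and
\[
\text{either}\quad \psi'\ge0,\ \ \psi''\ge-2\psi\psi',\qquad
\text{or}\quad |\psi'|\le\psi^2,\ \ |\psi''|\le\psi^3 .
\]
\end{itemize}
The first weight carries smallness backward in time and the second carries it in space. They
play the roles of the two weights in \cite{ESS,Tao}.

\begin{lemma}\label{carleman}
Let $\varphi$ be as in {\rm(W1)} or {\rm(W2)}, and put $F=|\nabla\varphi|^2+\partial_t\varphi$.
Let $f$ be smooth on $[t_1,t_2]\times\R^3$, with spatial support in a compact subset of
$B(0,1)$, which does not contain $0$ in case {\rm(W2)}. Then, with $v=e^\varphi f$,
\begin{align*}
\iint e^{2\varphi}\bigl(\sigma|\nabla f|^2+\sigma^3|f|^2\bigr)
\lesssim{}&\iint e^{2\varphi}|\partial_tf-\Delta f|^2\\
&+\int_{t=t_1}\bigl(|\nabla v|^2+|F||v|^2\bigr)+\int_{t=t_2}|F||v|^2 .
\end{align*}
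\end{lemma}

The proof is given in Appendix \ref{app}.

\section{Regularity and propagation of smallness}\label{sec:prop}

From now on $M\ge M_0$, where $M_0$ is a large absolute constant that is fixed last. In this
section $u$ is a classical solution on $[-M^9,0]$, and $\|u(t)\|_{\Bes{\infty}}\le M$ on this
interval. We put $\lambda_0:=M^{200}$. We are given a number $\Pi\ge\lambda_0$, and we assume
that the final vorticity is small in the sense that
\begin{equation}\label{final}
\|\zeta_\eta*\omega(0)\|_{L^\infty}\le\eta,\qquad\eta:=e^{-2\Pi}.
\end{equation}

\begin{definition}
For $-1\le t\le0$ let
\[
\Sigma(t):=\Bigl\{x\in\R^3:\max_{t\le s\le0}|\omega(s,x)|\ge1\Bigr\}.
\]
Let $U\subset\R^3$ and $\lambda>0$.
\begin{itemize}
\item $U$ is \emph{clear} at time $t$ if it does not meet $\Sigma(t)$.
\item $U$ \emph{has level} $\lambda$ at time $t$ if $|\omega|\le e^{-\lambda}$ on $[t,0]\times U$.
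\item The ball $B(y,R)$ is \emph{$\lambda$-regular} at time $t$ if $|u|\le\lambda^{1/3}/R$ on
$[t,0]\times B(y,(1-\lambda^{-1/4})R)$.
\end{itemize}
For $t>0$ these three properties hold by convention.
\end{definition}

The sets $\Sigma(t)$ are closed and decrease with $t$. Each of the three properties persists at
later times. A set with level $\lambda$ is clear, and has every smaller level. Lemma \ref{BS}
with $r=\lambda^{-1/4}R$ shows that
\begin{equation}\label{clearreg}
\text{a clear ball of radius $R\le8$ is $\lambda$-regular for every $\lambda\ge\lambda_0$.}
\end{equation}

When working in a ball $B(y,R)$, we pass to the solution $u^R(t,x):=Ru(R^2t,y+Rx)$, whose
vorticity is $\omega^R(t,x)=R^2\omega(R^2t,y+Rx)$. For a given $\lambda\ge\lambda_0$ we write
\[
\sigma=\lambda^{3/4},\qquad h=10^{-5}\lambda^{-1/2},\qquad \cB_i=B(0,1-i\lambda^{-1/4}).
\]
The next lemma is the form in which we use the Carleman inequality.

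\begin{lemma}\label{pointwise}
Let $\lambda\ge\lambda_0$ and $0<t_2-t_1\le e^\sigma$. Suppose that $|u^R|\le\lambda^{1/3}$ on
$[t_1-h^2,t_2]\times\cB_1$. Then
\begin{equation}\label{derivs}
|\nabla u^R|\lesssim\lambda,\qquad
|\nabla\omega^R|+|\nabla^2\omega^R|+|\partial_t\omega^R|\lesssim\lambda^2
\qquad\text{on }[t_1,t_2]\times\cB_2 .
\end{equation}
Let $\varphi$ be as in {\rm(W1)} or {\rm(W2)}. Let $\chi\in C_c^\infty(\cB_3)$ satisfy
$0\le\chi\le1$ and $|\nabla\chi|+|\nabla^2\chi|\le\lambda$, and let it vanish on $B(0,h)$ in
case {\rm(W2)}. Suppose that
\begin{align*}
e^\varphi(|\omega^R|+|\nabla\omega^R|)&\le\Xi
&&\text{on }[t_1,t_2]\times\supp\nabla\chi\text{ and on }\{t_1\}\times\supp\chi,\\
e^\varphi|\omega^R|&\le\Xi&&\text{on }\{t_2\}\times\supp\chi .
\end{align*}
If $t_1+h^2\le t\le t_2$, and if $\chi=1$ and $\varphi\ge\mu$ on $Z_h(t,x)$, then
\begin{equation}\label{ptw}
|\omega^R(t,x)|\le\bigl(e^{\sigma-\mu}\,\Xi\bigr)^{1/3}.
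\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{derivs} follow from Lemma \ref{local}(ii) with $r=h$ and from \eqref{vort}.
The function $f=\chi\omega^R$ therefore satisfies
\[
|\partial_tf-\Delta f|\lesssim\lambda^{1/3}|\nabla f|+\lambda|f|
+\lambda^2\bigl(|\omega^R|+|\nabla\omega^R|\bigr)\mathbf 1_{\supp\nabla\chi}.
\]
We insert this in Lemma \ref{carleman}. The first two terms are absorbed, because
$\lambda^{2/3}=\lambda^{-1/12}\sigma$ and $\lambda^2=\lambda^{-1/4}\sigma^3$. On the support of
$\chi$ we have $|F|+|\nabla\varphi|\le\lambda^C$. Hence
$\iint e^{2\varphi}|f|^2\le\lambda^Ce^\sigma\Xi^2$, and so
\[
\iint_{Z_h(t,x)}|\omega^R|^2\le\lambda^Ce^{\sigma-2\mu}\,\Xi^2 .
\]
Let $\beta=|\omega^R(t,x)|$ and $\ell=\beta\lambda^{-3}$. By \eqref{derivs}, we have
$\ell\le h^2$, and $|\omega^R|\ge\beta/2$ on $[t-\ell,t]\times B(x,\ell)$. So the last integral
is at least $c\beta^6\lambda^{-12}$. Since $\lambda$ is large, \eqref{ptw} follows.
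\end{proof}

Two consequences of \eqref{derivs} will help to estimate $\Xi$. First, suppose that $t_2=0$,
$e^{-M}\le R\le8$ and $\lambda\le\Pi$. Comparing $\omega^R(0)$ with
$\zeta_{\eta/R}*\omega^R(0)$ and using \eqref{final}, we get
\begin{equation}\label{finalR}
|\omega^R(0,\cdot)|\le R^2\eta+C\lambda^2\eta/R\le e^{-\lambda}\qquad\text{on }\cB_3 .
\end{equation}
Second, suppose that $|\omega^R|\le e^{-4\lambda/5}$ on $[t_1,t_2]\times B(0,2r_0)$, where
$h\le r_0\le1/4$. Taylor's formula with increment $e^{-2\lambda/5}$ gives
\begin{equation}\label{inner}
e^{\lambda/5}\bigl(|\omega^R|+|\nabla\omega^R|\bigr)\le1\qquad\text{on }[t_1,t_2]\times B(0,r_0).
\end{equation}

We begin by propagating the smallness of $\omega(0)$ backward in time.

\begin{proposition}[Backward propagation]\label{backward}
Let $e^{-M}\le R\le1$ and $\tau>0$ be such that $\lambda:=R^2/(80\tau)\in[\lambda_0,\Pi]$. If
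$B(y,R)$ is $\lambda$-regular at time $-8\tau$, then $\{y\}$ has level $\lambda/100$ at time
$-\tau$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{pointwise} with $t_1=-1/(20\lambda)$, $t_2=0$ and the weight (W1). We take
$\chi=1$ on $B(0,3/4)$, with support in $B(0,7/8)$. Then $\varphi\le\lambda/4$ everywhere, and
$\varphi\le0$ on $\supp\nabla\chi$ and at $t=t_1$. By \eqref{derivs} and \eqref{finalR} we may
take $\Xi=C\lambda^2$.

If $-1/(80\lambda)\le t\le0$, then $\varphi\ge\lambda/16-1$ on $Z_h(t,0)$. So \eqref{ptw} gives
$|\omega^R(t,0)|\le e^{-\lambda/50}$. This is enough, since
$R^{-2}\le e^{2M}\le e^{\lambda/100}$.
\end{proof}

\begin{proposition}[Hopf type estimate]\label{hopf}
Let $\delta=10^{-8}$. There is an absolute $\kappa\in(0,1)$ with the following property. Let
$e^{-M}\le R\le8$, $\lambda\in[\lambda_0,\Pi]$ and $t_0\ge-1$. Suppose that at time $t_0$ the
ball $B(y,R)$ is clear or $\lambda$-regular, and that $B(y,R/32)$ has level $\lambda$. If
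\[
\ell\ge2\lambda^{-1/5}R\qquad\text{and}\qquad|x-y|\le R-\ell,
\]
then $B(x,\ell/2)$ has level $\kappa\lambda\ell/(2R)$ at time $t_0+\delta R^2/\lambda$.
\end{proposition}

\begin{proof}
By \eqref{clearreg}, the ball $B(y,R)$ is $\lambda$-regular in both cases. We may assume that
$t_0+\delta R^2/\lambda\le0$. We apply Lemma \ref{pointwise} with $t_1=t_0/R^2+h^2$ and $t_2=0$,
noting that $t_2-t_1\le e^{2M}\le e^\sigma$. We use the weight (W2) with
\[
\psi(t)=\sigma+a\tanh(a(t-t_1)),\qquad a=10^{-5}\lambda .
\]
It is admissible because $\sigma\le\psi\le2a$, $0\le\psi'\le a^2$ and
$\psi''=-2(\psi-\sigma)\psi'$. We take $\chi=1$ on $\cB_4\setminus B(0,1/64)$, with support in
$\cB_3\setminus B(0,1/100)$.

On $\supp\chi$ we have $\varphi\le2\cdot10^4a=\lambda/5$. So by \eqref{inner} and
\eqref{finalR}, the inner part of $\supp\nabla\chi$ and the time $t_2$ contribute at most $1$ to
$\Xi$. On $\cB_3\setminus\cB_4$ we have $\varphi\lesssim\lambda\cdot\lambda^{-1/4}=\sigma$, and
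at $t=t_1$ we have $\varphi\le10^4\sigma$. By \eqref{derivs} we may therefore take
$\Xi=e^{C\sigma}$.

Let $t_0/R^2+\delta/\lambda\le t\le0$. Let $\xi$ satisfy $|\xi|\ge1/32$ and
$d:=1-|\xi|\ge\lambda^{-1/5}$. On $Z_h(t,\xi)$ we have $\chi=1$, and
\[
\varphi\ge a\tanh\bigl(a\delta/(2\lambda)\bigr)\,d=c\lambda d .
\]
Hence \eqref{ptw} gives $|\omega^R(t,\xi)|\le\exp((C\sigma-c\lambda d)/3)$. Now
$\lambda d\ge\lambda^{4/5}$ is much larger than $\sigma+M$, and $R^{-2}\le e^{2M}$. Thus
\[
|\omega(R^2t,y+R\xi)|\le e^{-\kappa\lambda d}
\]
with an absolute $\kappa\in(0,1)$. For $|\xi|<1/32$ this inequality holds by hypothesis. Every
point of $B(x,\ell/2)$ corresponds to some $d\ge\ell/(2R)\ge\lambda^{-1/5}$, and the proposition
follows.
\end{proof}

We next show that smallness also enters a region where no regularity is known in advance. The
argument uses a local version of Tao's epochs of regularity \cite{Tao}, followed by
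local-in-space smoothing in the spirit of \cite{JS,BP,KMT}.

\begin{proposition}[Crossing an irregular region]\label{crossing}
Let $e^{-M}\le\rho\le1$ and $t_0\ge-1$. If $B(z,\rho/4)$ has level $\lambda_0$ at time $t_0$,
then $B(z,4\rho)$ is clear at time $t_0+\rho^2$.
\end{proposition}

\begin{proof}
We may assume that $t_0+\rho^2\le0$. Fix $s\in[t_0+\rho^2/2,0]$, and put
\[
\lambda=\lambda_0,\qquad R=M^4\rho,\qquad r=M^{-13}\rho .
\]

\noindent{\sc Step 1.} \emph{An epoch of regularity.}
Lemma \ref{energy}(i) gives $\int_{s-R^2}^s\cH_{z,R}\lesssim M^8R$. By the pigeonhole principle
there is an interval $[s_1-r^2,s_1]\subset[s-\rho^2/2,s-\rho^2/4]$ with
\[
\int_{s_1-r^2}^{s_1}\cH_{z,R}\lesssim M^8R\,r^2/\rho^2=r/M .
\]
For $x\in B(z,R)$ we have $w_{x,r}\lesssim w_{z,R}$. So Lemma \ref{epsreg} gives
$|u|\lesssim1/r$ on $[s_1-r^2/4,s_1]\times B(z,R)$.

\smallskip
\noindent{\sc Step 2.} \emph{Unique continuation during the epoch.}
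We rescale $B(z,R)$ to the unit ball. Then $|u^R|\lesssim M^{17}$, hence
$|u^R|\le\lambda^{1/3}$, on a time interval of length $M^{-34}/4$. Let $[t_1,t_2]$ be the second
half of this interval, and let $\tau=M^{-34}/8$ be its length. We apply Lemma \ref{pointwise}
with the weight (W2) and
\[
\psi(t)=\sigma+4a\tau^{-2}(t-t_1)(t_2-t),\qquad a=M^{190}.
\]
Here $\sigma=M^{150}$, so $\sigma\le\psi\le2a$, $|\psi'|\le\sigma^2$ and $|\psi''|\le\sigma^3$.
We take $\chi=1$ on $\cB_4\setminus B(0,M^{-4}/8)$, with support in
$\cB_3\setminus B(0,M^{-4}/16)$.

On $\supp\chi$ we have $\varphi\lesssim M^{198}$, hence $\varphi\le\lambda/5$. By hypothesis,
\eqref{inner} applies with $r_0=M^{-4}/8$. On $\cB_3\setminus\cB_4$, and at the times $t_1$ and
$t_2$, we have $\varphi\lesssim M^{158}$. So we may take $\Xi=\exp(CM^{158})$.

Let $t$ be the midpoint of $[t_1,t_2]$, and let $M^{-4}/4\le|x|\le1/2$. Then $\varphi\ge a$ on
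$Z_h(t,x)$, and \eqref{ptw} gives $|\omega^R(t,x)|\le1$. For $|x|<M^{-4}/4$ this holds by
hypothesis. By Lemma \ref{BS}, we have found a time $s_2\in[s-\rho^2/2,s-\rho^2/4]$ such that
\[
|u(s_2,\cdot)|\lesssim M/R\qquad\text{on }B(z,R/4).
\]

\noindent{\sc Step 3.} \emph{Forward propagation.}
Let $R_1=M\rho$. Outside $B(z,R/4)$ we have $w_{z,R_1}\lesssim(R_1/R)^4w_{z,R}$. By Step 2 and
Lemma \ref{energy}(i),
\[
\cE_{z,R_1}(s_2)\lesssim M^2R^{-2}R_1^3+(R_1/R)^4M^4R\lesssim M^{-3}\rho .
\]
Since $s-s_2\le R_1^2/M^2$, Lemma \ref{energy}(ii) gives
$\int_{s_2}^s\cH_{z,R_1}\lesssim\rho/M$. For $x\in B(z,8\rho)$ we have
$w_{x,\rho/2}\lesssim w_{z,R_1}$. So Lemma \ref{epsreg} with radius $\rho/2$ gives
$|u(s,x)|\lesssim1/\rho$.

As $s$ was arbitrary, $B(z,8\rho)$ is $\lambda_0$-regular at time $t_0+\rho^2/2$. Proposition
\ref{hopf}, applied in this ball with $x=z$ and $\ell=8\rho$, shows that $B(z,4\rho)$ has a
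positive level at time $t_0+\rho^2$.
\end{proof}

For higher levels the waiting time can be made almost inversely proportional to the level.

\begin{proposition}[Clearing time]\label{clearing}
For $\gamma\in(0,1)$ there is $C_\gamma$ such that the following holds, provided $M$ is large in
terms of $\gamma$. Let $\lambda\in[\lambda_0,\Pi]$, $\lambda^2e^{-M}\le\rho\le1$ and
$t_0\ge-1$. If $B(z,\rho/4)$ has level $\lambda$ at time $t_0$, then $B(z,4\rho)$ is clear at
time $t_0+C_\gamma\lambda_0\lambda^{\gamma-1}\rho^2$.
\end{proposition}

\begin{proof}
Choose an integer $n$ with $n^{-\gamma}\le\kappa/64$. Put $\beta=\kappa/(8n)$ and
$C_\gamma=1/\beta$. If $\lambda\le\lambda_0/\beta$, then
$C_\gamma\lambda_0\lambda^{\gamma-1}\ge1$, and Proposition \ref{crossing} applies. By induction,
we may therefore assume that $\lambda>\lambda_0/\beta$ and that the statement holds for the level
$\beta\lambda$. Put $\rho'=\rho/n$, and note that $\rho'\ge(\beta\lambda)^2e^{-M}$.

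Suppose that $B(z,R)$ is clear at a time $t\ge t_0$, where $\rho/4\le R\le4\rho$. Let
$|x-z|=R-\rho'$. By Proposition \ref{hopf} with $\ell=\rho'$, the ball $B(x,\rho'/2)$ has level
$\beta\lambda$ at time $t+\rho^2/\lambda$. By the induction hypothesis, $B(x,4\rho')$ is clear
after a further time $C_\gamma\lambda_0(\beta\lambda)^{\gamma-1}\rho'^2$. These balls cover
$B(z,R+\rho')\setminus B(z,R)$.

Starting from $R=\rho/4$, we clear $B(z,4\rho)$ in at most $4n$ such rounds. The total time is at
most
\[
\Bigl(\frac{4n}\lambda+\frac{4\beta^{\gamma-1}}n\,C_\gamma\lambda_0\lambda^{\gamma-1}\Bigr)\rho^2
\le C_\gamma\lambda_0\lambda^{\gamma-1}\rho^2,
\]
because $C_\gamma\ge8n$ and $4\beta^{\gamma-1}/n\le32n^{-\gamma}/\kappa\le1/2$.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

\begin{lemma}[Key lemma]\label{key}
There are absolute constants $M_0\ge2$ and $C_0\ge200$ with the following property. Let
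$M\ge M_0$ and $N=\lceil M^{C_0}\rceil$. Let $u$ be a classical solution on $[-M^9,0]$ with
$\|u(t)\|_{\Bes{\infty}}\le M$ on this interval. If
\begin{equation}\label{window}
2^{-j}\|\dot\Delta_ju(0)\|_{L^\infty}\le8^{-N}\qquad\text{for all }|j|\le N,
\end{equation}
then $|\omega|\le1$ on $[-1/N,0]\times\R^3$.
\end{lemma}

\begin{proof}
We first fix the constants. With $\kappa$ from Proposition \ref{hopf}, let
\[
c_1=10^{-6},\qquad L=10^3,\qquad n_0=21^3,\qquad\kappa_1=(\kappa/4)^{100L+2}.
\]
Let $m_0\ge2$ be an integer with $L^{m_0}\ge(100L+1)/\kappa_1$, and put
\begin{equation}\label{DK}
D=(2n_0)^2(16/\kappa_1)^4,\qquad K=\bigl\lceil2n_0^2(16/\kappa_1)^2D^2\bigr\rceil .
\end{equation}
Since $27<L^{1/2}$, we can choose an integer $J>m_0$ so large that $\eps:=L^{-J}$ satisfies
\begin{equation}\label{Jchoice}
\eps\le1/D,\qquad n_0\bigl(L^3(J+1)\bigr)^{2K+m_0}\,27^J\le\eps^{-1/2}.
\end{equation}
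Define $\nu\in(1,2]$ by $\eps^{1-\nu}=D$. Put
\[
N_0=2n_0\eps^{-3},\qquad N_1=2n_0N_0/\eps,\qquad\Lambda=2^{3(N_1+3)/\eps},
\]
and define $\gamma\in(0,1)$ by $(\Lambda\eps^{-2})^{2\gamma}=\sqrt2$. All these numbers are
absolute constants, and $M_0$ is taken large in terms of them.

The remaining parameters depend on $M$. We put $k=\lceil1620\log_2M\rceil$ and
\[
\Pi=c_1^{-1}\lambda_0(\Lambda\eps^{-2})^k,\qquad
\rho_j=\eps^j,\qquad T_j=\Lambda^j/\Pi\qquad(0\le j\le k).
\]
Then
\begin{equation}\label{baselevel}
c_1\rho_j^2/T_j=\lambda_0(\Lambda\eps^{-2})^{k-j}.
\end{equation}
Both $\Pi$ and $1/\rho_k$ are bounded by $M^C$. In particular $\rho_k\ge\Pi^2e^{-M}$, so the
lower bounds on radii in Section \ref{sec:prop} will always hold. We choose $C_0$ so that
$N\ge20\Pi$. By \eqref{moll}, Bernstein's inequality and \eqref{window}, with $\eta=e^{-2\Pi}$,
\[
\|\zeta_\eta*\omega(0)\|_{L^\infty}\lesssim
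\sum_{j<-N}4^jM+\sum_{|j|\le N}4^j8^{-N}+\sum_{j>N}4^{-j}\eta^{-4}M\lesssim e^{-13\Pi}.
\]
Thus \eqref{final} holds, and the results of Section \ref{sec:prop} apply. Since $1/N\le T_0$, it
suffices to show that $\Sigma(-T_0)$ is empty.

Let $\sQ_j$ be the family of closed cubes of side $\rho_j$ with vertices in $\rho_j\Z^3$, and let
$x_Q$ be the center of a cube $Q$. For $Q\in\sQ_j$, let $\sN(Q)$ be the set of cubes of
$\sQ_{j+1}$ contained in the cube with center $x_Q$ and side $21\rho_j$. It has $n_0\eps^{-3}$
elements, and each cube of $\sQ_{j+1}$ belongs to $n_0$ of these sets.

For $Q\in\sQ_j$, we call $I=[t,t+\tau]\subset[-T_j,0]$ a \emph{$Q$-interval} if
\begin{itemize}
\item[(a)] $\lambda(I):=c_1\rho_j^2/\tau\le\Pi$;
\item[(b)] some ball $B(z,\rho_j/4)$ with $\dist(z,Q)\le2\rho_j$ has level $\lambda(I)$ at time $t$;
\item[(c)] $Q$ meets $\Sigma(t+\tau)$.
\end{itemize}
Let $\theta(Q)$ be the largest number of $Q$-intervals with disjoint interiors. It measures how
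long $Q$ resists the smallness next to it. Put
\[
\Theta(Q):=\begin{cases}\max\{\theta(Q),N_0\}&\text{if $Q$ meets }\Sigma(-T_j),\\
0&\text{otherwise.}\end{cases}
\]
Note that $\Theta(Q)\ge\theta(Q)$ in both cases. In Steps 1 to 4 we prove that
\begin{equation}\label{growth}
\eps\sum_{Q'\in\sN(Q)}\Theta(Q')^\nu\ge2n_0\,\Theta(Q)^\nu
\qquad\text{for }Q\in\sQ_j,\ 0\le j<k .
\end{equation}
Fix such a cube $Q$, and write $\rho=\rho_j$ and $\rho'=\rho_{j+1}$.

\medskip
\noindent\textbf{Step 1: leading the smallness around an obstacle.}
We call a $Q$-interval $I=[t,t+\tau]$ \emph{quiet} if every cube of $\sN(Q)$ that meets
$\Sigma(t)$ also meets $\Sigma(t+\tau)$. Let $I$ be quiet, and let $\lambda=\lambda(I)$. By
\eqref{baselevel}, $\kappa_1\eps\lambda\ge\lambda_0$.

We say that $Q'\in\sN(Q)$ is \emph{exposed} during $I$ if it meets $\Sigma(t+\tau)$, and some ball
$B(z',\rho'/4)$ with $\dist(z',Q')\le2\rho'$ has level $\kappa_1\eps\lambda$ at time $t+\tau/2$.
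In that case every subinterval of $[t+\tau/2,t+\tau]$ of length $\eps\tau/\kappa_1$ is a
$Q'$-interval. Hence
\begin{equation}\label{dose}
I\text{ contains at least }\frac{\kappa_1}{4\eps}\text{ $Q'$-intervals with disjoint interiors.}
\end{equation}
Let $e(I)$ be the number of cubes exposed during $I$.

Take $z$ as in (b), and put $R=\dist(z,\Sigma(t))$. By (b) and (c), $\rho/4\le R\le4\rho$. Choose
$y_I\in\Sigma(t)$ with $|y_I-z|=R$, and a cube $Q_I\in\sN(Q)$ containing $y_I$. For
$\rho'\le\ell\le\rho/4$, let $z_\ell$ be the point of the segment $[y_I,z]$ at distance $\ell$
from $y_I$. We apply Proposition \ref{hopf} in the clear ball $B(z,R)$. Since
$\delta R^2/\lambda\le\tau/4$, we find that
\begin{equation}\label{main}
B(z_\ell,\ell/2)\text{ has level }\frac{\kappa\lambda\ell}{8\rho}\text{ at time }t+\tau/4 .
\end{equation}
Here and below, the lower bound on $\ell$ in that proposition holds because
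$\eps\ge8\lambda_0^{-1/5}$. Taking $\ell=\rho'$, we see that $Q_I$ is exposed.

For $0\le m<J$, put $d_m=L^m\rho'$ and consider the shells
\[
\cA_m=\{x:d_m\le|x-y_I|\le2Ld_m\},\qquad
\cA_m^+=\{x:d_m/2\le|x-y_I|\le3Ld_m\}.
\]
We claim that if $1\le m\le J-m_0$ and $\Sigma(t)$ meets $\cA_m$, then some exposed cube meets
$\cA_m^+$.

Write $d=d_m$ and $r=d/10$. We join $x_0=z_d$ to a point of $\Sigma(t)\cap\cA_m$ by a chain
$x_0,x_1,\dots$ in $\cA_m$, with at most $100L$ steps of length at most $r$. This is done by moving
first along the inner sphere of $\cA_m$ and then radially. Let $R_i=\dist(x_i,\Sigma(t))$. Then
$R_0\ge d$, and $R_i=0$ at the end of the chain. Let $i_*$ be the first index with $R_{i_*}<4r$,
so that $R_{i_*}\ge3r$. Put
\[
\lambda^{(i)}=\Bigl(\frac\kappa4\Bigr)^i\frac{\kappa\lambda d}{8\rho},\qquad0\le i\le i_* .
\]
These levels satisfy $\Pi\ge\lambda^{(i)}\ge\kappa_1\lambda d/\rho\ge\lambda_0$.

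By \eqref{main}, $B(x_0,r)$ has level $\lambda^{(0)}$ at time $t+\tau/4$. If $i<i_*$, then
$B(x_i,4r)$ is clear. So Proposition \ref{hopf} with $\ell=2r$ passes from level $\lambda^{(i)}$ on
$B(x_i,r)$ to level $\lambda^{(i+1)}$ on $B(x_{i+1},r)$. Finally, let $y'\in\Sigma(t)$ be a point
nearest to $x_{i_*}$. Let $z'$ be the point of $[y',x_{i_*}]$ at distance $\rho'$ from $y'$.
Proposition \ref{hopf} in $B(x_{i_*},R_{i_*})$, with $\ell=\rho'$, gives $B(z',\rho'/2)$ the level
\[
\frac{\kappa\lambda^{(i_*)}\rho'}{8r}\ge\kappa_1\eps\lambda .
\]
The total waiting time in these applications is at most
\[
(100L+1)\,\frac{16\delta r^2\rho}{\kappa_1\lambda d}
\le\frac{100L+1}{\kappa_1L^{m_0}}\cdot\frac{\delta\rho^2}\lambda\le\frac\tau4 .
\]
The point $y'$ lies in $\cA_m^+\cap\Sigma(t)$, and it belongs to a cube of $\sN(Q)$. As $I$ is
quiet, this cube is exposed. The claim is proved.

A cube of side $\rho'$ meets at most two of the shells $\cA_m^+$ with $m\ge1$. Therefore
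\begin{equation}\label{shells}
\#\{0\le m<J:\ \Sigma(t)\cap\cA_m\ne\emptyset\}\le2e(I)+m_0 .
\end{equation}

\medskip
\noindent\textbf{Step 2: few exposed cubes force few contact cubes.}
Consider a family of quiet $Q$-intervals with disjoint interiors, each with $e(I)\le K$. Let $\sC$
be the set of the corresponding cubes $Q_I$. We claim that
\begin{equation}\label{few}
\#\sC\le\eps^{-1/2}.
\end{equation}
For each $Q'\in\sC$, select one interval $I$ of the family with $Q_I=Q'$. We order $\sC$ by the
positions of these intervals in time.

For $0\le m\le J$, let $U_m(Q')$ be the cube of side $L^m\rho'$, with vertices in
$L^m\rho'\Z^3$, that contains $Q'$. For $m<J$, let $Q''$ be the latest element of $\sC$ contained
in $U_{m+1}(Q')$. We call $m$ \emph{exceptional} for $Q'$ if $U_m(Q')$ and $U_m(Q'')$ are disjoint.

Suppose that $m$ is exceptional. Let $I=[t,t+\tau]$ and $I''$ be the intervals selected for $Q'$
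and $Q''$. Then $I''$ is later than $I$, so $y_{I''}\in\Sigma(t)$. Moreover
$d_m\le|y_{I''}-y_I|\le\sqrt3Ld_m$. So $\Sigma(t)$ meets the shell $\cA_m$ centered at $y_I$. By
\eqref{shells}, each $Q'$ has at most $2K+m_0$ exceptional indices.

Now we count. There are at most $n_0$ choices for $U_J(Q')$, and at most $(J+1)^{2K+m_0}$ choices
for the set of exceptional indices. The cube $U_{m+1}(Q')$ determines $Q''$. Given $U_{m+1}(Q')$,
there are thus at most $27$ choices for $U_m(Q')$ if $m$ is not exceptional, and at most $L^3$
choices if it is. Since $U_0(Q')=Q'$, the bound \eqref{few} follows from \eqref{Jchoice}.

\medskip
\noindent\textbf{Step 3: proof of \eqref{growth} when $\theta(Q)\ge N_0$.}
Take $n=\theta(Q)=\Theta(Q)$ $Q$-intervals with disjoint interiors. A cube that has become clear
stays clear. So at most $\#\sN(Q)\le n/2$ of these intervals are not quiet. We distinguish two
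cases. In both we use that $\sum a_i^\nu\ge l^{1-\nu}(\sum a_i)^\nu$ for $l$ nonnegative numbers
$a_i$.

Suppose first that at least $n/4$ quiet intervals have $e(I)\le K$. Let $\sC$ be the set of their
cubes $Q_I$. Since $Q_I$ is exposed during $I$, \eqref{dose} gives
$\sum_{Q'\in\sC}\theta(Q')\ge\kappa_1n/(16\eps)$. By \eqref{few} and \eqref{DK},
\[
\eps\sum_{Q'\in\sC}\theta(Q')^\nu
\ge\eps\cdot\eps^{\frac{\nu-1}2}\Bigl(\frac{\kappa_1n}{16\eps}\Bigr)^\nu
\ge\Bigl(\frac{\kappa_1}{16}\Bigr)^2D^{\frac12}n^\nu=2n_0n^\nu .
\]

Otherwise, at least $n/4$ quiet intervals have $e(I)>K$. Then \eqref{dose} gives
$\sum_{Q'\in\sN(Q)}\theta(Q')\ge\kappa_1Kn/(16\eps)$. By \eqref{DK},
\[
\eps\sum_{Q'\in\sN(Q)}\theta(Q')^\nu
\ge\eps\,(n_0\eps^{-3})^{1-\nu}\Bigl(\frac{\kappa_1Kn}{16\eps}\Bigr)^\nu
\ge\Bigl(\frac{\kappa_1}{16}\Bigr)^2\frac K{n_0D^2}\,n^\nu\ge2n_0n^\nu .
\]

\medskip
\noindent\textbf{Step 4: proof of \eqref{growth} when $\theta(Q)<N_0$.}
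We may assume that $Q$ meets $\Sigma(-T_j)$, so that $\Theta(Q)=N_0$. If all the $\eps^{-3}$ cubes
of $\sQ_{j+1}$ inside $Q$ meet $\Sigma(-T_{j+1})$, then the left-hand side of \eqref{growth} is at
least $\eps^{-2}N_0^\nu\ge2n_0N_0^\nu$.

Otherwise there is a chain $Q_0',\dots,Q_l'$ of adjacent cubes of $\sQ_{j+1}$ inside $Q$, with
$l\le3/\eps$, such that $Q_0'$ is clear at time $-T_{j+1}$ and $Q_l'$ meets $\Sigma(-T_j)$. Put
$s_i=2^{-i(N_1+3)}T_{j+1}$. By the choice of $\Lambda$ we have $s_l\ge T_j$. So $Q_0'$ is clear at
time $-s_0$, while $Q_l'$ is not clear at time $-s_l$. Hence there is an index $i$ such that $Q_i'$
is clear at time $-s_i$ and $Q_{i+1}'$ meets $\Sigma(-s_{i+1})$.

Let $\tau=2^ms_{i+1}$ with $0\le m<N_1$, so that $16\tau\le s_i$. For
$y\in B(x_{Q_i'},\rho'/4)$, the ball $B(y,\rho'/4)$ is clear at time $-16\tau$. By
\eqref{clearreg}, we may apply Proposition \ref{backward} to it with $2\tau$ in place of $\tau$.
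Its parameter $\lambda=\rho'^2/(2560\tau)$ lies in $[\lambda_0,\Pi]$, by \eqref{baselevel} and
because $T_j\le\tau\le T_{j+1}$. It follows that $B(x_{Q_i'},\rho'/4)$ has level $c_1\rho'^2/\tau$
at time $-2\tau$.

Thus each of the $N_1$ intervals $[-2\tau,-\tau]$ is a $Q_{i+1}'$-interval. We conclude that
$\eps\,\Theta(Q_{i+1}')^\nu\ge\eps N_1^\nu\ge2n_0N_0^\nu$. This completes the proof of
\eqref{growth}.

\medskip
\noindent\textbf{Step 5: conclusion.}
Suppose that some $Q_0\in\sQ_0$ meets $\Sigma(-T_0)$. Define
\[
\sF_0=\{Q_0\},\qquad\sF_{j+1}=\bigcup_{Q\in\sF_j}\sN(Q),\qquad
S_j=\rho_j\sum_{Q\in\sF_j}\Theta(Q)^\nu .
\]
All these cubes lie in $B(x_{Q_0},20)$. Summing \eqref{growth} over $\sF_j$ gives
$S_{j+1}\ge2S_j$. Since $S_0\ge1$, we obtain
\begin{equation}\label{lower}
S_k\ge2^k .
\end{equation}

To bound $S_k$ from above, we first count the cubes $Q\in\sF_k$ with $\Theta(Q)\ne0$. Let
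$r=4\rho_k$, and suppose that $\int_{-r^2}^0\cH_{x_Q,r}\le\eps_*r$. By Lemma \ref{epsreg},
$|u|\lesssim1/\rho_k$ on $Z_{2\rho_k}(0,x_Q)$. Then Proposition \ref{backward} applies at each
$y\in Q$, with $R=\rho_k$, $\tau=T_k$ and $\lambda=\lambda_0/(80c_1)$. It shows that $Q$ is clear
at time $-T_k$, that is, $\Theta(Q)=0$. On the other hand,
$\sum_{Q\in\sF_k}w_{x_Q,r}\lesssim w_{x_{Q_0},1}$. So Lemma \ref{energy}(i) gives
\begin{equation}\label{count}
\rho_k\,\#\{Q\in\sF_k:\Theta(Q)\ne0\}\lesssim\int_{-1}^0\cH_{x_{Q_0},1}\lesssim M^8 .
\end{equation}

Next we bound $\theta(Q)$ for $Q\in\sQ_k$. Take $Q$-intervals with disjoint interiors. By (a) and
\eqref{baselevel}, their levels lie in $[\lambda_0,\Pi]$. Consider those with
$\mu\le\lambda(I)<2\mu$, where $\mu=2^m\lambda_0\le\Pi$, and let $t$ be the left endpoint of the
first one. The point $z$ in (b) satisfies $Q\subset B(z,4\rho_k)$. By Proposition \ref{clearing},
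$Q$ is clear at time $t+C_\gamma\lambda_0\mu^{\gamma-1}\rho_k^2$. By (c), all these intervals end
before that time. Each has length at least $c_1\rho_k^2/(2\mu)$, so there are at most
$C\lambda_0\mu^\gamma$ of them. Summing over $m$, we get $\Theta(Q)\lesssim\lambda_0\Pi^\gamma$.

We combine this with \eqref{lower} and \eqref{count}. Using $\nu\le2$ and the definitions of $\Pi$
and $\gamma$, we find
\[
2^k\lesssim M^8\lambda_0^2\,\Pi^{2\gamma}\lesssim M^8\lambda_0^4\,2^{k/2}=M^{808}\,2^{k/2}.
\]
But $2^{k/2}\ge M^{810}$. For $M\ge M_0$ this is a contradiction, and the lemma is proved.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
Replacing $M$ by $M^{\log_2M_0}$ only changes $C_*$, so we may assume that $M\ge M_0$. Scaling
changes the Besov norms by at most an absolute factor, which is also absorbed by $C_*$. So we may
assume that $t=1$. Let $N$ be as in Lemma \ref{key}.

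By \eqref{hypA}, there are at most $8^{Nq}A$ indices $j$ with
$2^{-j}\|\dot\Delta_ju(1)\|_{L^\infty}>8^{-N}$. The sets $\{j:|j-(2N+1)i|\le N\}$, $i\ge1$, are
disjoint. So one of them, with $i\le8^{Nq}A+1$, contains no such index. Put $r=2^{-(2N+1)i}$ and
\[
\tilde u(s,x)=r\,u(1+r^2s,rx).
\]
This solution is defined on $[-r^{-2},0]\supset[-M^9,0]$, and it satisfies the hypotheses of Lemma
\ref{key}. Hence its vorticity is bounded by $1$ on $[-1/N,0]\times\R^3$. On this set Lemma
\ref{BS} gives $|\tilde u|\le CM\le\sqrt N$. By Lemma \ref{local}(ii),
$\|\nabla^\alpha\tilde u(0)\|_{L^\infty}\lesssim_{|\alpha|}N^{(1+|\alpha|)/2}$, that is,
\[
\|\nabla^\alpha u(1)\|_{L^\infty}\lesssim_{|\alpha|}\bigl(\sqrt N/r\bigr)^{1+|\alpha|}.
\]
Finally,
\[
\ln\bigl(\sqrt N/r\bigr)\le N+(2N+1)(8^{Nq}A+1)\le A\,e^{6Nq}\le A\exp\bigl(qM^{C_*}\bigr)
\]
for a suitable absolute constant $C_*$. This proves \eqref{mainbound}.
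\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
Write $X(t)=\|u(t)\|_{\Bes{q}}$ and $Y(t)=\|u(t)\|_{\Bes{\infty}}$, so that $Y\le X$. Both
functions are continuous on $[0,T_*)$, because $H^1\hookrightarrow\Bes{1}$. Leray's lower bound
\cite{Ler} states that $\|u(t)\|_{L^\infty}\gtrsim(T_*-t)^{-1/2}$. We compare it with Theorem
\ref{thm1} on $[0,t]$, with $M=M(t)$ and $A=(1+X(t))^q$. For $t$ close to $T_*$ this gives
\[
\tfrac14|\ln(T_*-t)|\le(1+X(t))^q\exp\bigl(qM(t)^{C_*}\bigr),
\]
and \eqref{rate1} follows.

If $M(t)$ is bounded, then \eqref{rate2} is immediate from \eqref{rate1}. Otherwise there are times
$t_n\nearrow T_*$ with $Y(t_n)=M(t_n)\ge2$, and \eqref{rate1} at these times gives \eqref{rate2}.
Since $Y\le X$, \eqref{rate2} shows that
$X^{C_*}+\ln X\ge q^{-1}\ln|\ln(T_*-t)|-O(1)$ along a sequence of times tending to $T_*$. This
implies \eqref{rate3}.
\end{proof}

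\appendix
\section{Proof of the Carleman inequality}\label{app}

\begin{proof}[Proof of Lemma \ref{carleman}]
We use the standard splitting into symmetric and antisymmetric parts, with an auxiliary
multiplier; see for instance \cite{FI}. It suffices to treat a real scalar function $f$. We have
$e^\varphi(\partial_tf-\Delta f)=\mathsf Sv+\mathsf Av$, where
\[
\mathsf Sv=-\Delta v-Fv,\qquad
\mathsf Av=\partial_tv+2\nabla\varphi\cdot\nabla v+(\Delta\varphi)v .
\]
For a smooth real function $\mathfrak m$,
\[
(\mathsf Sv+\mathsf Av)^2\ge(\mathsf Sv)^2+2\,\mathsf Sv\,\mathsf Av
\ge2\,\mathsf Sv\,\mathsf Av+2\mathfrak mv\,\mathsf Sv-\mathfrak m^2v^2 .
\]
Integration by parts in $x$ gives
\begin{align*}
2\int\mathsf Sv\,\mathsf Av&=\frac d{dt}\int\bigl(|\nabla v|^2-Fv^2\bigr)
+4\int\nabla^2\varphi(\nabla v,\nabla v)\\
&\qquad+\int\bigl(\partial_tF+2\nabla\varphi\cdot\nabla F-\Delta^2\varphi\bigr)v^2,\\
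2\int\mathfrak mv\,\mathsf Sv&=\int2\mathfrak m|\nabla v|^2-\int(\Delta\mathfrak m+2\mathfrak mF)v^2 .
\end{align*}
Therefore
\begin{multline}\label{identity}
\iint e^{2\varphi}(\partial_tf-\Delta f)^2\ge\Bigl[\int\bigl(|\nabla v|^2-Fv^2\bigr)\Bigr]_{t_1}^{t_2}\\
+\iint\Bigl((4\nabla^2\varphi+2\mathfrak m\,\mathrm{Id})(\nabla v,\nabla v)+Gv^2\Bigr),
\end{multline}
where
\[
G=\partial_tF+2\nabla\varphi\cdot\nabla F-2\mathfrak mF-\mathfrak m^2-\Delta\mathfrak m-\Delta^2\varphi .
\]
The term $\int|\nabla v|^2$ at time $t_2$ has a favorable sign, and we discard it. Also
$e^{2\varphi}|\nabla f|^2\le2|\nabla v|^2+2|\nabla\varphi|^2v^2$. So the lemma follows from
\eqref{identity} once we have chosen $\mathfrak m$ with
\begin{equation}\label{pc}
4\nabla^2\varphi+2\mathfrak m\,\mathrm{Id}\ge\sigma\,\mathrm{Id},\qquad
G\ge\sigma|\nabla\varphi|^2+\sigma^3 .
\end{equation}
We write $r=|x|<1$.

For (W1) we take $\mathfrak m=5\lambda$. Then
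$4\nabla^2\varphi+2\mathfrak m\,\mathrm{Id}=2\lambda\,\mathrm{Id}$ and
$F=4\lambda^2r^2+200\lambda^3(t-t_1)$. Since $t-t_1\le1/(20\lambda)$,
\[
G=200\lambda^3-72\lambda^3r^2-2000\lambda^4(t-t_1)-25\lambda^2\ge20\lambda^3 .
\]
As $|\nabla\varphi|\le2\lambda$ and $\sigma\le\lambda$, this gives \eqref{pc}.

For (W2) we take $\mathfrak m=6\psi r^{-4}$. The eigenvalues of $\nabla^2\varphi$ are
$6\psi r^{-4}$ and $-2\psi r^{-4}$, so
$4\nabla^2\varphi+2\mathfrak m\,\mathrm{Id}\ge4\psi r^{-4}\,\mathrm{Id}$. We have
$|\nabla\varphi|^2=4\psi^2r^{-6}$ and $F=4\psi^2r^{-6}+\psi'(r^{-2}-1)$, and a direct computation
gives
\[
G=48\psi^3r^{-10}+\bigl[\psi\psi'(4r^{-6}+12r^{-4})+\psi''(r^{-2}-1)\bigr]
-36\psi^2r^{-8}-96\psi r^{-6}.
\]
Since $\psi\ge\sigma\ge10$, the sum of the last two terms is at least $-8\psi^3r^{-10}$. The
bracket is nonnegative under the first alternative in (W2), and it is at least $-17\psi^3r^{-10}$
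under the second. Hence $G\ge20\psi^3r^{-10}$, and \eqref{pc} follows because $\psi\ge\sigma$.
\end{proof}

\end{document}
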